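\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Counting varieties over a fixed finite field]{Linear sections and the number of varieties over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

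\begin{abstract}
Over a finite field with at least $2^{12}$ elements, we show that there are no more minimal surfaces of general type with $K^2\le V$ than curves of genus at most $cV$, where $c$ is an absolute constant. The reverse comparison also holds, so the two counting functions have the same growth up to a linear change of variable. For smaller fields we need an extension of bounded degree. We prove a similar result in every dimension.
The main tool is a Bertini theorem in which the required size of the field depends only on the dimension and on the ratio of the sectional genus to the degree. It says that most rational curve sections have a geometrically irreducible component of almost full degree, which has few singular points and carries the whole geometric fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the number of varieties of bounded size over a fixed finite field $\F_q$. A \emph{variety} is always smooth, projective and geometrically connected, and so are the curves and surfaces that we count.

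Let $N_1(q,g)$ be the number of isomorphism classes of curves over $\F_q$ of genus at most $g$. For fixed $q$, de Jong and Katz \cite{dJK} proved that
\[\log N_1(q,g)=O(g\log g),\]
while hyperelliptic curves give a lower bound which is linear in $g$. Lipnowski and Tsimerman \cite{LT} discuss the problem of closing this gap. They also show that principally polarized abelian varieties can be far more numerous than the dimension of their moduli space suggests.

We consider the same problem in higher dimension. Let $N_2(q,V)$ be the number of isomorphism classes of minimal surfaces of general type over $\F_q$ with $K^2\le V$. Products of curves show that there are essentially at least as many surfaces as curves. In the other direction, the classical way to parametrize these surfaces is by Chow forms of pluricanonical models \cite{Cat, Kol}, and these have at least a constant times $V^3$ coefficients. The question is whether surfaces really are more numerous than curves. Our main result says that they are not.

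\begin{theorem}[Surfaces and curves have the same growth]\label{main}
There is an absolute constant $c$ such that the following hold for all $V\ge1$.
\begin{enumerate}
\item For every $q$ we have $N_1(q,V)\le N_2(q,cV)$.
\item For $q\ge 2^{12}$ we have $N_2(q,V)\le N_1(q,cV)$.
\item For every $q$ we have $N_2(q,V)\le N_1(q^{12},cV)$.
\end{enumerate}
\end{theorem}

There is a version in each dimension. The \emph{sectional genus} of a variety $X\subset\PP^r$ is the genus of a general curve section over $\overline{\F}_q$. Let $N_{n,\kappa}(q,d)$ be the number of $\F_q$-birational classes of $n$-dimensional varieties $X\subset\PP^r$, with $r$ arbitrary, such that $\deg X\le d$ and the sectional genus is at most $\kappa\deg X$.

\begin{theorem}[Growth in higher dimension]\label{higher}
Let $n\ge2$ and $\kappa\ge1$. There is $c=c(n,\kappa)$ such that
\[N_1(q,d)\le N_{n,\kappa}(q,3nd)\quad\text{and}\quad N_{n,\kappa}(q,d)\le N_1(q,cd)\]
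for all $d\ge1$ and all $q\ge400n^2(1+\kappa)^2$.
\end{theorem}

We do not determine the growth of $N_1$ itself, which remains open. The theorems show that the higher dimensional problems are equivalent to it. For $q$ in the stated ranges, an exponential bound for curves gives an exponential bound for surfaces and for $N_{n,\kappa}$. Conversely, superexponentially many varieties in one of these classes would give superexponentially many curves over the same field.

\subsection{Linear sections}
To compare a variety with a curve, one wants to cut it by hyperplanes defined over $\F_q$. The following example of Katz \cite{Katz} shows what can go wrong.

Consider the smooth surface
\[x_0^qx_1-x_0x_1^q+x_2^qx_3-x_2x_3^q=0\]
in $\PP^3$. It contains every rational line which is isotropic for the standard symplectic form. Each rational plane contains $q+1$ such lines, so every rational plane section is a union of lines. Here the degree $d$ is $q+1$, and the sectional genus $g$ satisfies $g/d<q/2$.

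There are two known remedies. One can take $q$ large in terms of the degree, as in Ballico \cite{Bal} and Cafure--Matera--Privitelli \cite{CMP}. One can also use hypersurfaces whose degree is large in terms of $X$, as in Gabber \cite{Gab}, Poonen \cite{Poo} and Charles--Poonen \cite{CP}. Neither suffices for Theorem \ref{main}. For instance, passing to a field whose size is a power of $d$ multiplies the logarithm of the count by about $\log d$, and this is the whole gap in the problem for curves.

We keep both the field and the hyperplanes, and allow a small proportion of the section to be bad. The condition on $q$ then involves only $n$ and $g/d$.

\begin{theorem}[Bertini theorem independent of the degree]\label{bertini}
Let $X\subset\PP^r$ be a variety over $\F_q$ of dimension $n\ge2$, degree $d$ and sectional genus $g$, and let $0<\eta\le1$. Choose linear forms $t_1,\dots,t_{n-1}$ over $\F_q$ independently and uniformly at random. With probability at least
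\[1-\frac{200n^2(1+g/d)^2}{\eta q},\]
the scheme $Z=X\cap\{t_1=\dots=t_{n-1}=0\}$ has an irreducible component $C$ with the following properties.
\begin{enumerate}
\item (Irreducibility) $C$ is geometrically irreducible of dimension one, and $\deg C>(1-\eta)d$.
\item (Smoothness) $Z$ is smooth at all but at most $\eta d$ geometric points of $C$.
\item (Lefschetz property) The normalization $\tC$ has genus at most $g$, and the map $\pi_1(\tC_{\overline{\F}_q})\to\pi_1(X_{\overline{\F}_q})$ is surjective.
\end{enumerate}
\end{theorem}

By Katz's example, any such statement needs $q$ to be at least of order $g/d$. Thus the dependence on $g/d$ is correct up to the exponent.

Here is one more application. Every abelian variety over a finite field is a quotient of a Jacobian \cite{Gab, Poo}, and Bruce and Li \cite{BL} gave effective bounds for the genus. We obtain the same bound as over an infinite field as soon as $q$ exceeds a polynomial in the dimension, although the degree is at least $n!$.

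\begin{corollary}[Jacobians covering abelian varieties]\label{abelian}
Let $A\subset\PP^r$ be an abelian variety over $\F_q$ of dimension $n\ge2$ and degree $d$. If $q>48n^2(n+1)^2$, then $A$ is a quotient of the Jacobian of a curve over $\F_q$ of genus at most $1+(n-1)d/2$.
\end{corollary}

\subsection{Formal neighbourhoods}
The second ingredient is a rigidity theorem for a variety along a curve with few singularities (Theorem \ref{rigid}). It shows that the function field is determined by the normalized curve, two divisors on it, and boundedly many rational functions on it. It also gives the irreducibility in Theorem \ref{bertini}.

Several classical ideas enter its proof. Extensions of a smooth curve are controlled by negative twists of its normal bundle, as in the work of Zak and L'vovsky \cite{Lv}. Formal functions along a positive subvariety can be counted by their leading terms, as in Hartshorne \cite{Har} and Bost \cite{Bost}. Nori \cite{Nori} showed that Lefschetz theorems survive for a nodal curve when the number of nodes is small compared with its self-intersection, and our inequality \eqref{index} is analogous to his bound for the index. Finally, the poles caused by singular points are estimated as in Eisenstein's theorem on algebraic power series \cite{DvdP}.

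\subsection{The structure of the paper}
Section 2 bounds the mean size of the singularities of a rational linear section (Theorem \ref{mean}). The key step compares these singularities with the multiplicity of a resultant, after which we apply the multiplicity estimate of Dvir--Kopparty--Saraf--Sudan \cite{DKSS}. Section 3 proves the rigidity theorem. The results stated above are deduced in Section 4, and Section 5 lists the problems that remain.

\section{Singularities of linear sections on average}

Let $k=\F_q$, let $X$ be a variety over $k$ of dimension $n\ge2$, and let $M$ be a line bundle on $X$. Put
\[\cJ:=\omega_X\otimes M^{n+1}.\]
For $z_0,\dots,z_n\in H^0(X,M)$, the wedge product of their $1$-jets is a section $W(z_0,\dots,z_n)$ of $\cJ$. In \'etale coordinates and a local trivialization of $M$, it is the determinant with rows $(z_i,\partial_1z_i,\dots,\partial_nz_i)$.

\begin{definition}[Admissible systems]
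A subspace $H\subset H^0(X,M)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $H$ generates $M$, and $\cJ$ is globally generated.
\item The morphism $\varphi$ defined by $H$ is unramified on a nonempty open set $U$ with $\dim\varphi(X\setminus U)\le n-2$.
\end{enumerate}
Its \emph{degree} is $d:=(M^n)>0$, and its \emph{sectional genus} $g$ is given by
\[\cJ\cdot M^{n-1}=2g-2+2d.\]
For $\tau\ge1$, we say that $H$ has \emph{slope at most $\tau$} if $\cJ\cdot M^{n-1}\le\tau d$.
\end{definition}

Being unramified on $U$ means that $H$ generates the $1$-jets of $M$ at each point of $U$. Note also that $M$ is big.

\begin{example}\label{ex}
(a) The linear forms on a variety $X\subset\PP^r$ form an admissible system, since the sections $W$ generate $\cJ$. Its slope is at most $2(1+g/d)$.

(b) Let $X$ be a minimal surface of general type. By Ekedahl \cite{Eke}, for $m\ge5$ the system $|mK_X|$ is base point free and embeds the canonical model. Hence $H^0(X,5K_X)$ is admissible, of degree $25K_X^2$ and slope at most $16/5$.
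\end{example}

For a tuple
\[a=(t_1,\dots,t_{n-1},s_0,s_1,s_2)\in H^0(X,M)^{n+2}\]
we write $t=(t_1,\dots,t_{n-1})$ and
\[J_1:=W(t,s_0,s_1),\qquad J_2:=W(t,s_0,s_2).\]
Where $J_1\ne0$, the scheme $\{t=0\}$ is smooth of dimension one.

\begin{definition}[Transverse components and their defect]
A \emph{transverse component} of $a$ is an irreducible component $C$ of $\{t=0\}_{\bar k}$ on which $J_1$ does not vanish identically. Its \emph{defect} is the effective divisor
\[\Sigma_C:=\gcd(J_1,J_2)+\gcd(s_0,s_1)\]
on the normalization $\tC$, where $\gcd$ denotes the divisor of common zeros of the pulled back sections. We set
\[\delta_C:=M\cdot C,\qquad \sigma_C:=\deg\Sigma_C.\]
\end{definition}

The section $s_0$ does not vanish identically on $C$. Otherwise its jet would be a combination of the jets of the $t_i$ at the generic point of $C$. So $\Sigma_C$ is well defined.

The proof of the main result of this section rests on four known facts.
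\begin{enumerate}
\item[(2.1)] (Mean multiplicity) Let $\Delta$ be a nonzero polynomial in $N$ variables over a field containing $\F_q$. Then
\[\sum_{a\in\F_q^N}\mult_a\Delta\le q^{N-1}\deg\Delta.\]
This is the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.

\item[(2.2)] (Hodge index inequality) For nef line bundles $\cJ$ and $M$,
\[(\cJ^2\cdot M^{n-2})(M^n)\le(\cJ\cdot M^{n-1})^2.\]
See \cite[Section 1.6]{Laz}.

\item[(2.3)] (Hensel's lemma) Let $R$ be a complete discrete valuation ring with valuation $v$, let $P$ be an $R$-point of a smooth $R$-scheme, and let $t$ be a tuple of functions near $P$. Suppose that $v(t(P))\ge1$ and that a minor of full row size of the Jacobian matrix of $t$ at $P$ has valuation $\beta<1/2$. Then $t$ has a zero which is congruent to $P$ modulo the elements of valuation at least $1-\beta$.

\item[(2.4)] (Resultants) Let $L_0,\dots,L_n$ be globally generated line bundles on $X$. There is a polynomial $\Res$ on $\prod_iH^0(X,L_i)$ with the following properties. It is homogeneous in the $i$-th argument, of degree equal to the intersection number of the $L_j$ with $j\ne i$. It is nonzero at tuples with no common zero. If $z_0,\dots,z_{n-1}$, over any algebraically closed extension, have finitely many common zeros $P_1,\dots,P_e$, listed with multiplicity, then
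\[\Res(z_0,\dots,z_{n-1},z)=\Res(z_0,\dots,z_{n-1},z')\prod_{l=1}^e\frac{z}{z'}(P_l)\]
whenever $z'$ vanishes at no $P_l$.
\end{enumerate}
We recall why (2.4) holds. The incidence variety of tuples with a marked common zero is a vector bundle over $X$, and $\Res$ is an equation for its push-forward as a cycle. Over the open set of $(z_0,\dots,z_{n-1})$ whose zero scheme is finite, that scheme is finite and flat. There the push-forward is the divisor of the norm of the last section \cite[Proposition 1.4]{Ful}. This gives the product formula, and by symmetry the degrees.

\begin{theorem}[Mean defect]\label{mean}
Let $H$ be admissible, of degree $d$, sectional genus $g$ and slope at most $\tau$. There is a function $\mu:H^{n+2}\to\mathbf{Z}_{\ge0}$, with mean value at most $6n\tau^2d/q$, such that the following hold for every $a\in H^{n+2}$. The sums run over the transverse components of $a$.
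\begin{enumerate}
\item Each $\tC$ has genus at most $g$, and $\sum_C\delta_C\le d$.
\item We have
\[\Big(d-\sum_C\delta_C\Big)+\sum_C\sigma_C\le2\mu(a).\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is contained in the following statement.

\begin{claim}\label{special}
Each $\tC$ has genus at most $g$, and $\sum_C\cF\cdot C\le\cF\cdot M^{n-1}$ for every nef line bundle $\cF$.
\end{claim}

A general $(n-1)$-tuple in $H\otimes\bar k$ has no common zero outside $U$. By Bertini's theorem \cite[Th\'eor\`eme 6.10]{Jou}, it cuts out a smooth connected curve, which has genus $g$ by adjunction. Deform $t$ to $t+\epsilon t'$ with $t'$ general, and let $\mathcal{Z}\subset X\times\operatorname{Spec}\bar k[[\epsilon]]$ be the closure of the generic curve. The family $\{t+\epsilon t'=0\}$ is smooth over the base at the generic point of each $C$. Hence each $C$ lies in the special fibre of $\mathcal{Z}$, and the inequality follows by flatness.

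After a finite base change, $\mathcal{Z}$ is dominated by a semistable model of its generic fibre. So $C$ is dominated by a component of a connected nodal curve of arithmetic genus $g$. This proves Claim \ref{special}.

Now let $\lambda$ be transcendental over $\bar k$, and let $\Lambda$ be an algebraic closure of $\bar k(\lambda)$. We treat two cases together:
\begin{equation}\label{cases}
(\cF,f_0,f_1)=(M,s_0,s_1)\qquad\text{or}\qquad(\cF,f_0,f_1)=(\cJ,J_1,J_2).
\end{equation}
In each case we define a polynomial on $H^{n+2}\otimes\Lambda$ by
\[\Delta_{\cF}(a):=\Res(t_1,\dots,t_{n-1},f_1-\lambda f_0,J_1).\]

\begin{claim}\label{generic}
For general $a\in H^{n+2}\otimes\Lambda$, the scheme $\{t=0,\ f_1=\lambda f_0\}$ is finite and $J_1$ vanishes nowhere on it. In particular $\Delta_{\cF}\ne0$.
\end{claim}

Only points of $U$ matter. At such a point the $1$-jets of the entries of $a$ are arbitrary. The equations $t=0$ and $f_1=\lambda f_0$ therefore have codimension $n$ in the space of parameters. It is enough to see that the further equation $J_1=0$ raises the codimension to $n+1$.

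In the first case this holds because, on the linear space cut out by these equations, $J_1=\pm s_0\det(\dd t,\dd(s_1-\lambda s_0))$ is not identically zero. In the second case we need $J_1=J_2=0$ to have codimension two among the parameters for which $t$ vanishes at the point. The jets of $t_1,\dots,t_{n-1},s_0$ are dependent in codimension two. When they are independent, the two equations say that the jets of $s_1$ and $s_2$ lie in a given hyperplane. Claim \ref{generic} follows.

Define
\[\mu(a):=\mult_a(\Delta_M\Delta_{\cJ}).\]
The sections $J_i$ have degree $n+1$ in $a$. By (2.2) and (2.4),
\[\deg\Delta_M\le n\tau d+(n+1)d,\qquad \deg\Delta_{\cJ}\le(n-1)\tau^2d+2(n+1)\tau d.\]
The sum is at most $(5n+2)\tau^2d\le6n\tau^2d$. By (2.1), the mean of $\mu$ is at most $6n\tau^2d/q$.

The next claim is the heart of the proof. Let $\deg_Cf$ be the degree of the map $f=f_1/f_0:\tC\to\PP^1$, which is zero if $f$ is constant.

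\begin{claim}\label{loss}
For every $a\in H^{n+2}$, in both cases of \eqref{cases},
\[\sum_C\deg_Cf\ge\cF\cdot M^{n-1}-2\mult_a\Delta_{\cF}.\]
\end{claim}

Choose a general $b\in H^{n+2}\otimes\Lambda$, and write $t^\epsilon$, $f_i^\epsilon$, $J_1^\epsilon$ for the sections attached to $a+\epsilon b$. They are congruent to $t$, $f_i$, $J_1$ modulo $\epsilon$. The polynomial $\Delta_{\cF}(a+\epsilon b)$ vanishes to order exactly $\mult_a\Delta_{\cF}$ at $\epsilon=0$, and the conclusion of Claim \ref{generic} holds over $\Lambda((\epsilon))$.

Let $P_1,\dots,P_e$ be the solutions of $t^\epsilon=0$, $f_1^\epsilon=\lambda f_0^\epsilon$, listed with multiplicity, so that $e=\cF\cdot M^{n-1}$. They are defined over a finite extension of $\Lambda((\epsilon))$, and they extend to its valuation ring. We normalize the valuation by $v(\epsilon)=1$. Sections are evaluated at $P_l$ using a local generator at the reduction of $P_l$.

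Pick $z'\in H^0(X_\Lambda,\cJ)$ which vanishes at none of these reductions. The element $\Res(t^\epsilon,f_1^\epsilon-\lambda f_0^\epsilon,z')$ lies in $\Lambda[\epsilon]$, so (2.4) gives
\[\sum_{l=1}^e v\big(J_1^\epsilon(P_l)\big)\le\mult_a\Delta_{\cF}.\]
Consequently at least $e-2\mult_a\Delta_{\cF}$ of the points $P=P_l$ satisfy
\begin{equation}\label{half}
v\big(J_1^\epsilon(P)\big)<1/2.
\end{equation}

We show that the reduction of such a point lies over the generic point of a transverse component. Locally $J_1^\epsilon$ belongs to the ideal $(t^\epsilon,f_0^\epsilon,f_1^\epsilon)$. This is trivial in the second case, and in the first it follows by expanding the determinant along its first column. Hence \eqref{half} gives
\[v\big(f_0^\epsilon(P)\big)<1/2.\]
Since $t^\epsilon(P)=0$, expansion along the rows of $t^\epsilon$ shows that some $(n-1)\times(n-1)$ minor of the Jacobian matrix of $t^\epsilon$ at $P$ has valuation less than $1/2$. The same is then true for $t$, and $v(t(P))\ge1$. By (2.3), there is a point $P'$ with $t(P')=0$ which agrees with $P$ modulo the elements of valuation greater than $1/2$. It follows that $J_1(P')\ne0$, that $f_0(P')\ne0$, and that $f(P')$ is a unit with residue $\lambda$.

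Thus $P'$ lies on a transverse component $C$. Because $f(P')\notin\bar k$, it defines an embedding of $\bar k(C)$ into our valued field. The residue of $f$ is transcendental over $\bar k$, so $v$ is trivial on $\bar k(f)$, and hence on the algebraic extension $\bar k(C)$. Therefore the reduction of $P'$, which is also the reduction of $P$, lies over the generic point of $C$.

Over the generic point of $C$, the scheme $\{t=0,\ f_1=\lambda f_0\}\subset X_\Lambda$ is the fibre of $f:\tC_\Lambda\to\PP^1$ above $\lambda$. It consists of isolated points of total length $\deg_Cf$. By Nakayama's lemma, the number of $P_l$ which reduce to an isolated point is at most the length of that point. So at most $\sum_C\deg_Cf$ of the $P_l$ satisfy \eqref{half}. This proves Claim \ref{loss}.

Finally, $\deg_Cf=\cF\cdot C-\deg\gcd(f_0,f_1)$, so Claim \ref{loss} reads
\[\Big(\cF\cdot M^{n-1}-\sum_C\cF\cdot C\Big)+\sum_C\deg\gcd(f_0,f_1)\le2\mult_a\Delta_{\cF}.\]
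Add the two cases. The bracket for $\cF=\cJ$ is nonnegative by Claim \ref{special}, and dropping it gives (ii).
\end{proof}

\section{Formal neighbourhoods of singular curves}

In this section $k$ is a finite field or its algebraic closure, and $M$ is any big line bundle on a variety $X$ over $k$ of dimension $n\ge2$.

\subsection{Frames and their expansions}

\begin{definition}[Principal components and frames]
A transverse component $C$ of $a\in H^0(X,M)^{n+2}$ is \emph{principal} if
\[\sigma_C\le\frac{\delta_C}{4n}.\]
A \emph{frame} is a quadruple $(X,M,a,C)$ in which $C$ is a principal component defined over $k$.
\end{definition}

Given a frame, put
\[u_i:=t_i/s_0,\qquad x:=s_1/s_0,\qquad y:=s_2/s_0,\]
and write $u=(u_1,\dots,u_{n-1})$. Let $x_0,y_0\in F:=k(C)$ be the restrictions of $x,y$, and let $B$ be the divisor of $s_0$ on $\tC$. The \emph{trace} of the frame is the tuple
\[(\tC,B,\Sigma_C,x_0,y_0).\]
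It does not record the map $\tC\to X$. When two frames have isomorphic traces, we fix an isomorphism and identify them. We drop the subscript $C$ from $\Sigma,\delta,\sigma$. Thus $\deg B=\delta$, and $x_0,y_0$ lie in the Riemann--Roch space $L(B)$.

Trivializing $M$ by $s_0$, we find, with a common sign,
\[J_1=\pm s_0^{n+1}\,\dd u_1\wedge\dots\wedge\dd u_{n-1}\wedge\dd x,\qquad J_2=\pm s_0^{n+1}\,\dd u_1\wedge\dots\wedge\dd u_{n-1}\wedge\dd y.\]
Hence $\dd x_0\ne0$, and on $C$ we have
\begin{equation}\label{ratio}
J_2/J_1=\dd y_0/\dd x_0.
\end{equation}
Moreover $(u,x):\{s_0J_1\ne0\}\to\mathbf{A}^n$ is \'etale. The degree of any fibre of this map is at most the degree of its generic fibre. Applied over $\bar k$ to the generic point of the line $u=0$, this gives
\begin{equation}\label{fibre}
[k(X):k(u,x)]\ge\sum_{C'}\deg_{C'}x,
\end{equation}
where $C'$ runs over all transverse components of $a$.

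By \'etaleness there is a unique isomorphism of $k$-algebras
\[E_1:\widehat{\mathcal{O}}_{X,C}\to F[[u]]\]
which fixes $u$, induces the identity on the residue field and sends $x$ to $x_0$. If $\dd y_0\ne0$, there is likewise a unique $E_2$ which sends $y$ to $y_0$. The \emph{expansion} of the frame is the series
\[Y:=E_1(y)=\sum_\alpha y_\alpha u^\alpha.\]

\subsection{Rigidity}

\begin{theorem}[Rigidity along a principal component]\label{rigid}
\leavevmode
\begin{enumerate}
\item (Uniqueness) A tuple $a$ has at most one principal component. For a frame we have $[k(X):k(u,x)]<2\delta$.
\item (Successive coefficients) Suppose that two frames have the same trace, and that their expansions satisfy $Y\equiv Y'$ modulo $(u)^j$ with $j\ge1$. Then for $|\alpha|=j$,
\[(y_\alpha-y'_\alpha)\,\dd x_0\in H^0\big(\tC,\Omega^1((3-j)B+2j\Sigma)\big).\]
\item (Reconstruction) If two frames have the same trace and the same expansion, then their varieties are birational over $k$.
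\end{enumerate}
\end{theorem}

\begin{proof}
For a geometric point $P$ of $\tC$, let $B_P$ and $\Sigma_P$ be the multiplicities of $B$ and $\Sigma$ at $P$. Put $i(P)=1$ if $\dd y_0/\dd x_0$ is regular at $P$, and $i(P)=2$ otherwise. The index $i(P)$ depends only on the trace. The map $E_{i(P)}$ is defined, and \eqref{ratio} gives
\begin{equation}\label{chart}
\ord_PJ_{i(P)}\le\Sigma_P.
\end{equation}

\begin{claim}\label{poles}
Let $z\in H^0(X,M^m)$, and write $E_{i(P)}(z/s_0^m)=\sum z_\alpha u^\alpha$. Then
\begin{equation}\label{pole}
\ord_Pz_\alpha\ge-(m-|\alpha|)B_P-2|\alpha|\Sigma_P.
\end{equation}
\end{claim}

We may assume $k=\bar k$. Put $i=i(P)$, let $R$ be the completed local ring of $\tC$ at $P$, and trivialize $M$ near the image of $P$. With $\rho$ the coordinate on $\mathbf{G}_m$, consider the map
\[\Phi:=(\rho t_1,\dots,\rho t_{n-1},\rho s_0,\rho s_i)\]
from an open subset of $X\times\mathbf{G}_m$ to $\mathbf{A}^{n+1}$. The map $\tC\to X$ and the value $\rho=1$ define an $R$-point $\gamma$. In formal coordinates $\xi$ centred at $\gamma$,
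\[\Phi(\gamma+\xi)=\Phi(\gamma)+\Theta\xi+Q(\xi).\]
Here all coefficients lie in $R$, the series $Q$ has order at least two, and $\theta:=\det\Theta$ has order $\ord_PJ_i$.

Let $T=(T_1,\dots,T_{n-1})$ be indeterminates. We solve
\[\Phi(\gamma+\xi)=\Phi(\gamma)+(T,0,0).\]
After the substitutions $T=\theta^2T'$ and $\xi=\theta\xi'$, this becomes
\[\xi'=\operatorname{adj}(\Theta)\big((T',0,0)-\theta^{-2}Q(\theta\xi')\big).\]
The right hand side has coefficients in $R$ and no linear term in $\xi'$. By recursion there is a solution with entries in $(T')R[[T']]$. Hence the coefficient of $T^\alpha$ in $(\rho^mz)(\gamma+\xi)$ lies in $\theta^{-2|\alpha|}R$.

Evaluation at $\gamma+\xi$ is a homomorphism $\mathcal{O}_{X,C}\to\operatorname{Frac}(R)[[T]]$ which lifts the residue map. It sends $u$ to $T/s_0(\gamma)$, and it sends $s_i/s_0$ to its restriction to $C$. By \'etaleness it equals $E_i$ followed by the substitution $u=T/s_0(\gamma)$. Since $(\rho s_0)(\gamma+\xi)=s_0(\gamma)$, we obtain
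\[(\rho^mz)(\gamma+\xi)=\sum_\alpha s_0(\gamma)^{m-|\alpha|}z_\alpha T^\alpha.\]
Together with \eqref{chart}, this proves Claim \ref{poles}.

We next compare the two expansions. Suppose that $\dd y_0\ne0$, and put $\psi:=E_1\circ E_2^{-1}$. This automorphism of $F[[u]]$ fixes $u$, is the identity modulo $(u)$, and sends $y_0$ to $Y$. In particular it preserves the lowest order term of every series. The field $F$ is finite and separable over $k(y_0)$, so $\psi$ modulo $(u)^j$ is determined by $Y$ modulo $(u)^j$.

\begin{claim}\label{switch}
In the situation of (ii), assume that $\dd y_0\ne0$. Then
\[E_2(x)-E_2'(x')\equiv-(Y-Y')\frac{\dd x_0}{\dd y_0}\pmod{(u)^{j+1}},\]
where primes refer to the second frame.
\end{claim}

Indeed $\psi\equiv\psi'$ modulo $(u)^j$. So $\psi-\psi'$ induces a derivation $F\to(u)^j/(u)^{j+1}$, which sends $y_0$ to $Y-Y'$. For any series $G$ with constant term $G_0$, it follows that
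\[(\psi-\psi')(G)\equiv(Y-Y')\frac{\dd G_0}{\dd y_0}\pmod{(u)^{j+1}}.\]
We have $\psi(E_2(x))=x_0=\psi'(E_2'(x'))$, and therefore
\[\psi\big(E_2(x)-E_2'(x')\big)=-(\psi-\psi')\big(E_2'(x')\big).\]
As $\psi$ preserves lowest order terms, Claim \ref{switch} follows.

We can now prove (ii), one point $P$ at a time. The differentials $\dd x_0$ and $\dd y_0$ have poles bounded by $2B$. If $i(P)=1$, apply Claim \ref{poles} to $s_2$ in both frames. If $i(P)=2$, let $x_\alpha$ and $x'_\alpha$ be the coefficients of $E_2(x)$ and $E_2'(x')$. Claim \ref{switch} gives
\[(y_\alpha-y'_\alpha)\,\dd x_0=-(x_\alpha-x'_\alpha)\,\dd y_0,\]
and we apply Claim \ref{poles} to $s_1$. In both cases the order at $P$ is at least $-(3-j)B_P-2j\Sigma_P$, as required.

For (i) and (iii), take two frames with the same trace and the same expansion. They are allowed to coincide. Use $E_1$ and $E_1'$ to embed $k(X)$ and $k(X')$ in the fraction field of $F[[u]]$. Let $K$ be their compositum, which is a finite extension of $K_0:=k(u,x_0)$.

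\begin{claim}\label{degree}
We have
\begin{equation}\label{index}
[K:K_0]\le\frac{\delta^n}{(\delta-2\sigma)^{n-1}}<2\deg x_0.
\end{equation}
\end{claim}

Let $S_m\subset F[[u]]$ be the $k$-span of the products
\[E_1(z/s_0^{l})\,E_1'(z'/s_0'^{\,m-l}),\]
where $0\le l\le m$, $z\in H^0(X,M^l)$ and $z'\in H^0(X',M'^{\,m-l})$. Let $G\in S_m\cap(u)^j$. We show that its coefficients of degree $j$ lie in $L((m-j)B+2j\Sigma)$.

The bound \eqref{pole} is linear in $(m,|\alpha|)$, so it passes to sums of products. This settles the points with $i(P)=1$. If $i(P)=2$, then $\psi=\psi'$ because $Y=Y'$. Hence $\psi^{-1}(G)$ is the same sum of products with $E_2,E_2'$ in place of $E_1,E_1'$, and its coefficients satisfy \eqref{pole}. In degree $j$ they agree with those of $G$.

Filter $S_m$ by the powers of $(u)$. Since $\dim L(D)\le\max(0,\deg D+1)$ for every divisor $D$ on $\tC$, we get, as $m\to\infty$,
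\begin{align*}
\dim S_m&\le\sum_{j\ge0}\binom{j+n-2}{n-2}\max\big(0,\ m\delta-j(\delta-2\sigma)+1\big)\\
&=\frac{\delta^n}{(\delta-2\sigma)^{n-1}}\cdot\frac{m^n}{n!}+O(m^{n-1}).
\end{align*}
On the other hand, $S_1$ contains $1,u_1,\dots,u_{n-1},x_0$, and $S_mS_{m'}\subset S_{m+m'}$. Because $M$ and $M'$ are big, the union of the $S_m$ generates $K$. So some $S_{m_0}$ contains a basis of $K$ over $K_0$, and
\[\dim S_{m+m_0}\ge[K:K_0]\binom{m+n}{n}.\]
This proves the first inequality in \eqref{index}. For the second, the definition of $\Sigma$ gives $\deg x_0\ge\delta-\sigma$, and
\[\Big(1-\frac{\sigma}{\delta}\Big)\Big(1-\frac{2\sigma}{\delta}\Big)^{n-1}\ge1-(2n-1)\frac{\sigma}{\delta}>\frac12.\]
Claim \ref{degree} is proved.

By \eqref{fibre}, both $k(X)$ and $k(X')$ have degree at least $\deg x_0$ over $K_0$. By \eqref{index}, both have index less than two in $K$. Hence they are equal, which is (iii).

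Taking the two frames equal gives $[k(X):k(u,x)]<2\deg_Cx\le2\delta$. Over $\bar k$ this applies to every principal component of $a$. If there were two of them, $C$ and $C'$, then $\deg_Cx+\deg_{C'}x$ would exceed $[\bar k(X):\bar k(u,x)]$, contrary to \eqref{fibre}. This gives (i).
\end{proof}

\section{Applications}

\subsection{The Bertini theorem}
From now on $k=\F_q$. We prove Theorem \ref{bertini} for all admissible systems.

\begin{proposition}[Existence of frames]\label{exist}
Let $H\subset H^0(X,M)$ be admissible, of degree $d$, sectional genus $g$ and slope at most $\tau$, and let $0<\eta\le1$. Outside a proportion at most $48n^2\tau^2/(\eta q)$ of $H^{n+2}$, every tuple $a$ has a principal component $C$ defined over $k$ with
\[\delta_C>(1-\eta)d,\qquad\sigma_C<\frac{\eta d}{4n}.\]
The curve $\tC$ has genus at most $g$, and $\pi_1(\tC_{\bar k})\to\pi_1(X_{\bar k})$ is surjective.
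\end{proposition}

\begin{proof}
By Theorem \ref{mean} and Markov's inequality, $2\mu(a)<\eta d/(4n)$ outside the stated proportion. Fix such an $a$. If it had no principal component, Theorem \ref{mean} would give
\[2\mu(a)\ge\Big(d-\sum_C\delta_C\Big)+\frac1{4n}\sum_C\delta_C\ge\frac d{4n},\]
which is impossible. So there is a principal component $C$. It is unique by Theorem \ref{rigid}(i). Hence it is Galois invariant, and thus defined over $k$. The other transverse components are not principal, so the same computation gives
\[\sigma_C+\frac{d-\delta_C}{4n}\le2\mu(a)<\frac{\eta d}{4n}.\]
This yields both inequalities. The genus bound is Theorem \ref{mean}(i).

Let $\pi:X'\to X_{\bar k}$ be a connected finite \'etale cover. The connected components of $\tC_{\bar k}\times_{X_{\bar k}}X'$ are the normalizations of the irreducible components of $\pi^{-1}(C)$. Each of the latter is a transverse component of $\pi^*a$ whose defect is the pull-back of $\Sigma_C$, so it is principal. The bundle $\pi^*M$ is big, so there is only one of them by Theorem \ref{rigid}(i). Thus every connected cover stays connected over $\tC_{\bar k}$, which is the asserted surjectivity.
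\end{proof}

\begin{proof}[Proof of Theorem \ref{bertini}]
Apply Proposition \ref{exist} to Example \ref{ex}(a), with $\tau=2(1+g/d)$, and forget $s_0,s_1,s_2$. Both $J_1$ and $J_2$ vanish at every point of $C$ where $Z$ is not smooth. So there are at most $\sigma_C$ such points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{abelian}]
Here $\cJ=M^{n+1}$, so we may take $\tau=n+1$, and $g=1+(n-1)d/2$. Proposition \ref{exist} with $\eta=1$ gives a map $\tC\to A$ over $k$ which is surjective on geometric fundamental groups. The induced homomorphism from the Jacobian of $\tC$ to $A$ is surjective on $\ell$-adic Tate modules for $\ell\nmid q$. Hence it is surjective.
\end{proof}

\subsection{Counting varieties}

\begin{proposition}[Comparison up to an exponential factor]\label{count}
Let $n\ge2$ and $\tau\ge1$, let $d$ be a positive integer, and let $q>96n^2\tau^2$. The $n$-dimensional varieties over $\F_q$ which carry an admissible system of degree at most $d$ and slope at most $\tau$ fall into at most
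\[q^{(8\tau)^nd}\,N_1(q,\tau d/2)\]
birational classes over $\F_q$.
\end{proposition}

\begin{proof}
Let $X$ carry such a system, of degree $d_X\le d$. Its sectional genus is at most $\tau d_X/2$. Proposition \ref{exist} with $\eta=1/2$ gives a frame on $X$ with $d_X/2<\delta\le d_X$. The genus $g_C$ of $\tC$ therefore satisfies
\[g_C\le\tau d/2,\qquad 2g_C-2\le2\tau\delta.\]
By Theorem \ref{rigid}(iii), it is enough to count the traces and the expansions of such frames.

There are at most $N_1(q,\tau d/2)$ choices for $\tC$. By Weil's bound its class number is at most $(1+\sqrt q)^{2g_C}\le q^{3g_C}$. So it has at most $q^{3g_C+d+2}$ effective divisors of degree at most $d$, and $B$ and $\Sigma$ are among them. Each of $x_0$ and $y_0$ lies in $L(B)$, which has at most $q^{d+1}$ elements. Since $6g_C+4d+6\le13\tau d$, the number of traces is at most
\[q^{13\tau d}N_1(q,\tau d/2).\]

Now fix a trace. As $2\sigma\le\delta/4$, the line bundle in Theorem \ref{rigid}(ii) has degree
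\[2g_C-2+(3-j)\delta+2j\sigma\le(5\tau-3j/4)\delta.\]
Its space of sections has dimension at most $6\tau d$, and it is zero for $j\ge7\tau$. Once the coefficients of degree less than $j$ are known, each $y_\alpha$ with $|\alpha|=j$ therefore takes at most $q^{6\tau d}$ values, and only one value if $j\ge7\tau$. There are at most $(8\tau)^{n-1}$ multi-indices with $|\alpha|<7\tau$. So the number of expansions is at most $q^{\frac34(8\tau)^nd}$.

The proposition follows because $13\tau\le\frac14(8\tau)^n$.
\end{proof}

The exponential factor can be absorbed into the genus.

\begin{lemma}[Double covers]\label{absorb}
There is an absolute constant $c_0$ such that, for every $q$ and all positive integers $g,m$, there are at least $q^mN_1(q,g)$ isomorphism classes of curves over $\F_q$ with genus between $2$ and $c_0(g+m)$.
\end{lemma}

\begin{proof}
Put $e=c_1(g+m)$, where $c_1$ is a large absolute integer, and let $C$ be a curve of genus at most $g$. By Weil's bound, $C$ has at least $q^{e/2}$ closed points of degree $e$. Moreover $|\Aut_k(C)|\le q^{c_2g}$ for an absolute constant $c_2$. Indeed this order is $O(q^3)$ in genus zero or one, and it is $O(g^4)$ in higher genus by Stichtenoth \cite{Sti1}.

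For each closed point $P$ of degree $e$, Riemann--Roch gives a function $f$ with polar divisor $P$. Let $C'\to C$ be defined by $z^2=f$ if $q$ is odd, and by $z^2+z=f$ if $q$ is even. This separable double cover is ramified at $P$, so $C'$ is geometrically connected. Its different has degree between $e$ and $2e$. Hence it has at most two branch points of degree $e$, and the genus of $C'$ lies between $e/2-1$ and $2g+e$.

By Castelnuovo's inequality \cite[Section 3.11]{Sti2}, a function field over $k$ with two distinct subfields of index two and genus at most $g$ has genus at most $4g+1$. For $c_1$ large, $C'$ therefore determines $C$, and it determines $P$ up to at most $2|\Aut_k(C)|$ possibilities. The number of curves $C'$ is thus at least
\[\tfrac12\,q^{e/2-c_2g}N_1(q,g)\ge q^mN_1(q,g).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (ii), apply Proposition \ref{count} to Example \ref{ex}(b), with $\tau=16/5$ and $d=25\lfloor V\rfloor$. This is allowed because $96\cdot4\cdot(16/5)^2<2^{12}$. Birational minimal surfaces of general type are isomorphic, so
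\[N_2(q,V)\le q^{2^{14}V}N_1(q,40V).\]
Lemma \ref{absorb} now gives (ii).

For (iii), put $Q=q^{12}$, and let $X$ be one of the surfaces counted by $N_2(Q,V)$. The Galois group of $\F_Q/\F_q$ is cyclic, so $X$ has at most $|\Aut_{\F_Q}(X)|$ forms over $\F_q$. The automorphism group acts on $H=H^0(X,5K_X)$. We have $\dim H\le d+2$, by the usual lower bound for the degree of a nondegenerate surface.

Choose a frame on $X$ as in Proposition \ref{exist}. The orbit of $(t_1,s_0,s_1)\in H^3$ has at most $Q^{3d+6}$ elements. Its stabilizer acts faithfully on $\F_Q(X)$ and fixes $\F_Q(u,x)$, so it has order less than $2d$ by Theorem \ref{rigid}(i). Hence
\[N_2(q,V)\le2d\,Q^{3d+6}N_2(Q,V),\]
and (iii) follows from (ii) and Lemma \ref{absorb}.

For (i), fix a curve $C_0$ of genus two over $\F_q$. If $C$ has genus $g_C\ge2$, then $C\times C_0$ is minimal of general type with $K^2=8(g_C-1)$. A nonconstant map from a curve to a curve of genus at least two has no deformations, because the pulled back tangent bundle has negative degree. So every morphism from $C\times C_0$ to such a curve factors through one of the projections. An isomorphism $C\times C_0\cong C'\times C_0$ therefore preserves or exchanges the factors, and in both cases $C\cong C'$. Apply this to the curves provided by Lemma \ref{absorb} with $m=1$.
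\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
The second inequality follows from Example \ref{ex}(a), Proposition \ref{count} with $\tau=2(1+\kappa)$, and Lemma \ref{absorb}.

For the first, let $C$ have genus $g_C\le d$. A curve over a finite field has line bundles of every degree. One of degree $2g_C+1$, together with $\mathcal{O}(1)$, embeds $C\times\PP^{n-1}$ with degree $n(2g_C+1)\le3nd$ and sectional genus $g_C$. The birational class of this product determines $C$, since a rational map from $\PP^{n-1}$ to a curve of positive genus is constant, and $\PP^1$ is the only curve of genus zero.
\end{proof}

\section{Questions}

The restriction on $q$ in Theorem \ref{main}(ii) comes only from the factor $1/q$ in Theorem \ref{mean}. A version of that estimate for hypersurface sections might remove it.
\begin{enumerate}
\item[\textbf{(Q5.1)}] Does an analogue of Theorem \ref{bertini} hold over every finite field, for hypersurfaces whose degree is bounded in terms of $n$, $g/d$ and $\eta$ alone?
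\end{enumerate}

Katz's example and Theorem \ref{bertini} place the true threshold for $q$ between the orders $g/d$ and $(g/d)^2$.
\begin{enumerate}
\item[\textbf{(Q5.2)}] Can $(1+g/d)^2$ be replaced by $1+g/d$ in Theorem \ref{bertini}?
\end{enumerate}

By Theorem \ref{higher}, a positive answer to the last question would show that there are superexponentially many curves.
\begin{enumerate}
\item[\textbf{(Q5.3)}] Are there $n$, $\kappa$ and $q\ge400n^2(1+\kappa)^2$ for which $d^{-1}\log N_{n,\kappa}(q,d)$ is unbounded?
\end{enumerate}

\end{document}
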